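\documentclass[a4paper,12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{lmodern}
\usepackage{fullpage}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\bigO}{\mathcal{O}}
\newcommand{\Mat}[1]{\mathsf{M}_{#1}(\CC)}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\DeclareMathOperator{\alg}{alg}
\DeclareMathOperator{\Ind}{Ind}

\title{Stable subgroups, $p$-adic averaging, and a classification-free
bound in Jordan's theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove, without the classification of finite simple groups, that every
finite subgroup of $\GL_n(\CC)$ has an abelian normal subgroup of index
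$e^{\bigO(n\log n)}$. The exponent is optimal up to a constant factor. The
best previous classification-free bound, $e^{\bigO(n^2/\log n)}$, is due to
Blichfeldt and is more than a century old. More precisely, a prime $p$ divides
our index at most $6(n-1)/(p-1)$ times. We deduce this from a dimension-free
theorem that applies to all subgroups simultaneously.

The proof refines a $p$-subgroup step by step and charges each loss of order
to a chain of semisimple matrix algebras. It uses the potential with which
Lichter, Ponomarenko, and Schweitzer analyzed the Weisfeiler-Leman algorithm.
A $p$-adic averaging argument then shows that any two groups on which the
refinement stops either commute or generate an infinite group.
\end{abstract}

\section{Introduction}

Jordan's theorem is one of the foundations of the theory of linear groups.
Published in 1878~\cite{Jordan}, it states that a finite subgroup of
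$\GL_n(\CC)$ has an abelian normal subgroup whose index is bounded in terms of
$n$ alone. Informally, a finite matrix group can only be very large because it
contains many simultaneously diagonalizable matrices. We write $J(n)$ for the
least bound that is valid in dimension $n$.

This paper concerns the growth of $J(n)$. The symmetric group shows that
$J(n)\geq (n+1)!$ for $n\geq 4$. The geometric proof of Bieberbach and
Frobenius~\cite{Frobenius} packs balls into the unitary group, which has
dimension $n^2$, and leads to the upper bound $e^{\bigO(n^2)}$.
Blichfeldt~\cite{Blichfeldt} treated one Sylow subgroup at a time and obtained
$e^{\bigO(n^2/\log n)}$. The gap was closed only by means of the
classification of finite simple groups. With it, Weisfeiler~\cite{Weisfeiler}
obtained $e^{\bigO(n\log n)}$, and Collins~\cite{Collins} showed that
$J(n)=(n+1)!$ for $n\geq 71$. Whether the correct order of growth can be
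established without the classification has remained open. To our knowledge
not even $e^{o(n^2/\log n)}$ had been reached; see~\cite{Breuillard,Green} for
recent accounts of the two kinds of bounds.

We settle this problem by proving a statement about all subgroups at once.
For a finite group $H\leq\GL_n(\CC)$, let $r(H)$ be the sum of the degrees of
the irreducible constituents of the $H$-module $\CC^n$, counted \emph{without}
multiplicity. Thus $r(H)\leq n$. For an integer $m\geq0$ put
\[
  \mu(m):=\prod_{p\text{ prime}}p^{\lfloor m/(p-1)\rfloor}.
\]

\begin{theorem}\label{thm:main}
Every finite group $G\leq\GL_n(\CC)$ has an abelian normal subgroup $A$ such
that, for every subgroup $H\leq G$,
\[
  |H:H\cap A|\quad\text{divides}\quad\mu\bigl(6(r(H)-1)\bigr).
\]
If $H$ is abelian, the factor $6$ can be replaced by $5$.
\end{theorem}

The proof uses only Sylow's theorems, basic representation theory, and the
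$p$-adic absolute value. The case $H=G$ gives the bound on $J(n)$.

\begin{corollary}\label{cor:jordan}
Every finite subgroup of $\GL_n(\CC)$ has an abelian normal subgroup whose
index divides $\mu(6n-6)$. In particular,
$\log J(n)\leq 6n\log n+\bigO(n)$.
\end{corollary}

As a numerical bound on $J(n)$, Corollary~\ref{cor:jordan} is weaker than the
value found by Collins; what it adds is independence from the classification.
Theorem~\ref{thm:main} appears to be new even if the classification is
allowed, because its bound on the $p$-part of $|H:H\cap A|$ does not depend on
the ambient dimension. For example, let $G$ be primitive, so that $A$ consists
of scalars, and let $H$ be an abelian $p$-subgroup with $w$ distinct weights.
Blichfeldt's method bounds the order of $H$ modulo scalars by $6^{w-1}$.
Theorem~\ref{thm:main} replaces the base $6$ by $p^{5/(p-1)}$, which is
smaller for $p\geq7$ and tends to $1$. The $5$ in this exponent cannot be
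lowered below $4$ (Section~\ref{sec:lower}).

\subsection{Our technique}

Our starting point is an idea from graph isomorphism testing. Lichter,
Ponomarenko, and Schweitzer~\cite{LPS} lowered the bound on the iteration
number of the Weisfeiler-Leman algorithm from $\bigO(n^2/\log n)$ to
$\bigO(n\log n)$. They attach a semisimple algebra
$\bigoplus_i\Mat{a_i}\subseteq\Mat{n}$ to each stage of a refinement and
measure progress by $\sum_i(2a_i-1)$. Like the dimension, this potential is
strictly monotone along chains, but it never exceeds $2n-1$.

We apply the potential to the algebras spanned by $p$-groups. Every finite
$p$-group permutes the axes of some coordinate system. We show that each
factor $p$ in the order of this permutation group accounts for at least $p-1$
units of potential (Theorem~\ref{thm:frame}). This suggests a refinement of
$p$-groups: pass to a proper subgroup whenever the potential drops by at least
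$p-1$ for each factor $p$ that is lost. We run the refinement with the slightly
larger potential $\sum_i(6a_i-1)$ and call a group \emph{stable} if no step is
possible. The potential is linear in $n$, so every $p$-group has a stable
subgroup of index $p^{\bigO(n/p)}$. The product of these indices over all
primes is $e^{\bigO(n\log n)}$.

It remains to show that the stable subgroups of a finite group commute with
one another (Theorem~\ref{thm:commute}). They thereby take over the role of
the elements close to the identity in the geometric proof. Let $B$ be
generated by the stable subgroups inside one Sylow $p$-subgroup. We encode
each conjugate of $B$ by a tensor and add up these tensors along the orbits of
a stable group. Stability forces all orbits but one to be long, and the sum
over a long orbit is $p$-adically small. It follows that all the tensors are
equal, and hence that $B$ is normal.

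\subsection{Related work}

The number $\mu(m)$ resembles Minkowski's bound~\cite{Minkowski} on the orders
of finite subgroups of $\GL_m(\mathbb{Q})$. Schur's extension of that bound
depends on the field generated by the traces (see~\cite{Serre}), whereas
Theorem~\ref{thm:main} makes no assumption on the field.

For a single large prime, sharper classification-free results are classical.
Building on work of Brauer~\cite{Brauer}, Feit and Thompson~\cite{FT} proved
that the Sylow $p$-subgroup of a finite subgroup of $\GL_n(\CC)$ is abelian and
normal if $p>2n+1$. The exponent in Blichfeldt's bound comes from the roughly
$n/\log n$ primes below $n$, each of which contributes a factor
$e^{\bigO(n)}$. These are the primes on which we gain.
See~\cite[Chapter~14]{Isaacs} for the classical theory. For cyclic $H$, lower
bounds on $r(H)$ are known as Hall-Higman type theorems, and precise ones have
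been proved for families of simple groups, for instance in~\cite{TZ}.
Robinson~\cite{Robinson} used the classification to improve the bound of
Collins for groups with restricted composition factors.

Larsen and Pink~\cite{LP} gave a classification-free extension of Jordan's
theorem to arbitrary fields. Bajpai and Dona~\cite{BD} made it explicit, with a
bound that over $\CC$ is much larger than Blichfeldt's. Chains of semisimple
algebras were recently used by D\"oring and Neuen~\cite{DN} to remove the
logarithmic factor from the result of~\cite{LPS}.

Besides the potential of~\cite{LPS}, we borrow several ideas. Working prime by
prime with monomial forms of $p$-groups is Blichfeldt's strategy. Induction on
reducible centralizers, in order to make conjugates almost disjoint, occurs in
the work of Feit and Thompson~\cite{FT}. Splitting a sum over cosets into the
orbits of a $p$-group is the standard transfer argument, here combined with a
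norm estimate. Finally, weighing the order of a subgroup against a second
invariant is in the spirit of Chermak and Delgado~\cite{CD}, and our group $B$
is weakly closed for the same reason as the Thompson subgroup.

\section{Preliminaries}

Throughout, $p$ is a prime, $V$ is a complex vector space of dimension
$n\geq1$, and all $p$-groups are finite. We identify $V$ with $\CC^n$ when
convenient. For a finite group $H\leq\GL(V)$ we write $\alg(H)$ for the linear
span of $H$ in $\Mat{n}$. By the theorems of Maschke and Wedderburn,
\[
  \alg(H)\cong\Mat{a_1}\oplus\dots\oplus\Mat{a_k},
\]
where $a_1,\dots,a_k$ are the degrees of the distinct irreducible constituents
of the $H$-module $V$.

If $H$ is abelian, these constituents are homomorphisms
$\lambda\colon H\to\CC^\times$, called the \emph{weights} of $H$. The
\emph{weight projection} $e_\lambda$ is the projection of $V$ onto the common
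eigenspace for $\lambda$ along the other common eigenspaces. The weight
projections form a basis of $\alg(H)$.

A \emph{frame} is a set of $n$ lines whose direct sum is $V$. If a group
permutes the lines of a frame, its \emph{kernel} on the frame is the subgroup
that maps each line to itself. We use the following two standard facts;
see~\cite[Chapter~6]{Isaacs}.

\begin{enumerate}
\item[(F1)] Every irreducible representation of a $p$-group is monomial.
Hence every $p$-subgroup of $\GL(V)$ permutes some frame.
\item[(F2)] Let $N$ be a normal subgroup of index $p$ in a finite group $Q$,
and let $U$ be an irreducible $N$-module. Either $U$ has $p$ pairwise
non-isomorphic $Q$-conjugates and $\Ind_N^Q U$ is irreducible, or $U$ is
isomorphic to all its $Q$-conjugates and $\Ind_N^Q U$ is the direct sum of $p$
pairwise non-isomorphic extensions of $U$.
\end{enumerate}

\section{The Algebra Spanned by a \texorpdfstring{$p$}{p}-Group}

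In this section we recall the potential from~\cite{LPS} and relate it to
indices in $p$-groups.

\subsection{A Potential for Semisimple Algebras}

For a semisimple algebra $\cA\cong\Mat{a_1}\oplus\dots\oplus\Mat{a_k}$ define
\[
  r(\cA):=\sum_{i=1}^k a_i
  \qquad\text{and}\qquad
  s(\cA):=\sum_{i=1}^k(2a_i-1).
\]
Both functions are additive on direct sums and vanish on the zero algebra. The
inequality for $s$ in the next lemma is~\cite[Lemma~8]{LPS}. We recall the
argument, which also gives the inequality for $r$.

\begin{lemma}[\cite{LPS}]\label{lem:monotone}
If $\cA\subseteq\cB$ are semisimple matrix algebras, then
$r(\cA)\leq r(\cB)$ and $s(\cA)\leq s(\cB)$.
\end{lemma}

\begin{proof}
Each simple summand $\Mat{a_i}$ of $\cA$ projects injectively into some simple
summand $\Mat{b_j}$ of $\cB$. Assign $i$ to one such $j$, and let $I_j$ be the
set of indices assigned to $j$. The diagonal matrix units of the summands in
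$I_j$ give $\sum_{i\in I_j}a_i$ nonzero pairwise orthogonal idempotents in
$\Mat{b_j}$. So $\sum_{i\in I_j}a_i\leq b_j$. This implies
$\sum_{i\in I_j}(2a_i-1)\leq2b_j-1$, whether or not $I_j$ is empty. Now sum
over $j$.
\end{proof}

For a finite group $H\leq\GL(V)$ we abbreviate $r(\alg(H))$ and $s(\alg(H))$
to $r(H)$ and $s(H)$. This agrees with the notation of the introduction. If
$H$ is abelian, both numbers equal the number of weights of $H$.

\subsection{Potential and Index}

If a $p$-group permutes a frame, then the index of its kernel divides $n!$ and
so is at most $p^{(n-1)/(p-1)}$. We need a relative form of this classical
bound, in which $n-1$ is replaced by a difference of potentials.

\begin{theorem}\label{thm:frame}
Let $Q\leq\GL(V)$ be a $p$-group that permutes a frame with kernel $Q_0$. Then
\[
  (p-1)\log_p|Q:Q_0|\leq s(Q)-s(Q_0).
\]
\end{theorem}

We will descend from $Q$ to $Q_0$ in steps of index $p$. The following lemma
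handles one step of the resulting chain of algebras.

\begin{lemma}\label{lem:step}
Let $Q\leq\GL(V)$ be finite and let $N$ be a normal subgroup of index $p$.
Suppose that $V$ has a $Q$-submodule isomorphic to $\Ind_N^QU$ for some
irreducible $N$-module $U$. Then $s(Q)\geq s(N)+p-1$.
\end{lemma}

\begin{proof}
Let $e$ be the central idempotent of $\alg(N)$ that projects onto the sum of
the isotypic components belonging to the $Q$-conjugates of $U$. It commutes
with $Q$, so it is central in $\alg(Q)$ as well.

By Frobenius reciprocity, each irreducible $Q$-constituent of $eV$ occurs in
$\Ind_N^QU$. Conversely, $eV$ contains the given copy of $\Ind_N^QU$. Hence the
two modules have the same irreducible constituents. Let $a:=\dim U$. In the
first case of (F2),
\[
  e\alg(N)\cong\Mat{a}^{\oplus p}
  \quad\text{and}\quad
  e\alg(Q)\cong\Mat{pa},
\]
and the values of $s$ differ by $(2pa-1)-p(2a-1)=p-1$. In the second case,
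\[
  e\alg(N)\cong\Mat{a}
  \quad\text{and}\quad
  e\alg(Q)\cong\Mat{a}^{\oplus p},
\]
and they differ by $(p-1)(2a-1)\geq p-1$. For the complementary summands,
Lemma~\ref{lem:monotone} gives $s((1-e)\alg(N))\leq s((1-e)\alg(Q))$. The claim
follows because $s$ is additive.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:frame}]
We use induction on $|Q:Q_0|$, the case $Q=Q_0$ being trivial. Otherwise some
line $L$ of the frame has a stabilizer $S\neq Q$. Let $N$ be a maximal subgroup
of $Q$ containing $S$. Then $N$ is normal of index $p$, and its kernel on the
frame is $Q_0$ because $Q_0\leq S$.

The lines in the $Q$-orbit of $L$ span a submodule isomorphic to
$\Ind_S^QL\cong\Ind_N^Q(\Ind_S^NL)$. So Lemma~\ref{lem:step} applies with any
irreducible constituent $U$ of $\Ind_S^NL$. Together with the induction
hypothesis for $N$ it yields
\[
  s(Q)-s(Q_0)\geq(p-1)+(p-1)\log_p|N:Q_0|=(p-1)\log_p|Q:Q_0|.\qedhere
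\]
\end{proof}

\section{Subgroup Refinement}

We now define the refinement. For a finite group $H\leq\GL(V)$ put
\[
  \sigma(H):=s(H)+4r(H).
\]
The first term will pay for Theorem~\ref{thm:frame}, and the second for the
four tensor factors that appear in Section~\ref{sec:averaging}. By
Lemma~\ref{lem:monotone}, $\sigma$ is monotone under inclusion of groups.
Moreover
\begin{equation}\label{eq:range}
  5\leq\sigma(H)\leq6r(H)-1,
  \qquad\text{and}\qquad
  \sigma(H)=5r(H)\ \text{ if $H$ is abelian.}
\end{equation}

Let $Q\leq\GL(V)$ be a $p$-group. A \emph{refinement step} replaces $Q$ by a
proper subgroup $Q'$ that satisfies
\begin{equation}\label{eq:step}
  (p-1)\log_p|Q:Q'|\leq\sigma(Q)-\sigma(Q').
\end{equation}
We call $Q$ \emph{stable} if it has no such subgroup. The trivial group is
stable. Stability depends only on the action of $Q$ on $V$ and not on an
ambient group, and it is preserved under conjugation in $\GL(V)$.

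\begin{lemma}\label{lem:descent}
Every $p$-group $Q\leq\GL(V)$ has a stable subgroup $Q^*$ with
\[
  (p-1)\log_p|Q:Q^*|\leq\sigma(Q)-5.
\]
\end{lemma}

\begin{proof}
Apply refinement steps until a stable group $Q^*$ is reached. Add up the
inequalities~\eqref{eq:step} along the chain, and use $\sigma(Q^*)\geq5$.
\end{proof}

Inside a $p$-group, the stable subgroups are easy to locate.

\begin{lemma}\label{lem:diagonal}
Let $P\leq\GL(V)$ be a $p$-group that permutes a frame. Then every stable
subgroup of $P$ lies in the kernel of $P$ on this frame. Consequently, the
stable subgroups of any $p$-group generate an abelian group, and every stable
group is abelian.
\end{lemma}

\begin{proof}
Let $Q\leq P$ be stable and let $Q_0$ be its kernel on the frame. By
Theorem~\ref{thm:frame} and the monotonicity of $r$,
\[
  (p-1)\log_p|Q:Q_0|\leq s(Q)-s(Q_0)\leq\sigma(Q)-\sigma(Q_0).
\]
Stability forces $Q=Q_0$. The remaining claims follow from (F1), since the
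kernel on a frame consists of simultaneously diagonal matrices.
\end{proof}

To argue by induction on the dimension, we also need that stability survives
restriction to an invariant subspace.

\begin{lemma}\label{lem:restrict}
Let $C\leq\GL(V)$ be a stable $p$-group and let $U\neq0$ be a $C$-invariant
subspace. Then the image $\bar C$ of $C$ in $\GL(U)$ is stable.
\end{lemma}

\begin{proof}
The group $C$ is abelian by Lemma~\ref{lem:diagonal}. Let $\bar C'$ be a proper
subgroup of $\bar C$ and let $C'$ be its preimage in $C$. Partition the weights
of $C$ on $V$ into classes according to their restrictions to $C'$. Then
$r(C)-r(C')$ is the sum of $|K|-1$ over all classes $K$. The number
$r(\bar C)-r(\bar C')$ is obtained in the same way after discarding the weights
that do not occur in $U$, along with the classes that become empty. It is
therefore not larger. Using the stability of $C$ and~\eqref{eq:range}, we get
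\[
  (p-1)\log_p|\bar C:\bar C'|=(p-1)\log_p|C:C'|
  >5\bigl(r(C)-r(C')\bigr)\geq\sigma(\bar C)-\sigma(\bar C').\qedhere
\]
\end{proof}

\section{Stable Subgroups of Finite Groups}

In this section we extend the commutativity statement of
Lemma~\ref{lem:diagonal} from $p$-groups to arbitrary finite groups.

\begin{theorem}\label{thm:commute}
The stable $p$-subgroups of a finite group $G\leq\GL(V)$ generate an abelian
normal $p$-subgroup of $G$.
\end{theorem}

We first prove two lemmas on $p$-adic size, then Theorem~\ref{thm:commute},
and finally the results stated in the introduction.

\subsection{Averaging over Long Orbits}\label{sec:averaging}

Extend the $p$-adic absolute value of $\mathbb{Q}$ to a non-archimedean
absolute value $|\cdot|_p$ on $\CC$, for instance through a field embedding of
$\CC$ into an algebraic closure of $\mathbb{Q}_p$. Then $|p|_p=1/p$ and
$|x+y|_p\leq\max\{|x|_p,|y|_p\}$. Every root of unity has absolute value $1$,
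and a primitive $p$-th root of unity $\zeta$ satisfies
$|1-\zeta|_p=p^{-1/(p-1)}$.

For an abelian $p$-group $C\leq\GL(V)$ we set
\[
  \Delta(C):=p^{(r(C)-1)/(p-1)}.
\]
The usual formula for a weight projection has the denominator $|C|$.
Interpolation gives a formula whose denominator depends only on the number of
weights.

\begin{lemma}\label{lem:denominator}
Let $C\leq\GL(V)$ be an abelian $p$-group. Every weight projection of $C$ can
be written as $\sum_{c\in C}\alpha_c\,c$ with $|\alpha_c|_p\leq\Delta(C)$ for
all $c\in C$.
\end{lemma}

\begin{proof}
Fix a weight $\lambda$. For each weight $\nu\neq\lambda$, the image of
$\nu/\lambda$ is a nontrivial $p$-group of roots of unity. Hence there is
$c_\nu\in C$ such that $\nu(c_\nu)/\lambda(c_\nu)$ is a primitive $p$-th root
of unity. Evaluating both sides on each common eigenspace shows that
\[
  e_\lambda=\prod_{\nu\neq\lambda}
  \frac{c_\nu-\nu(c_\nu)I}{\lambda(c_\nu)-\nu(c_\nu)}.
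\]
The product of the numerators is a linear combination of elements of $C$ with
coefficients of absolute value at most $1$. Each of the $r(C)-1$ denominators
has absolute value $p^{-1/(p-1)}$.
\end{proof}

\begin{lemma}\label{lem:average}
Let $G\leq\GL(V)$ be finite, let $B\leq G$ be an abelian $p$-group, and let
$C\leq B$. Let $C$ act by conjugation on the set $\Omega$ of $G$-conjugates
of $B$. If every orbit other than $\{B\}$ has more than $\Delta(C)^4$ elements,
then $\alg(B')=\alg(B)$ for all $B'\in\Omega$.
\end{lemma}

\begin{proof}
Let $G$ act on $W:=\Mat{n}\otimes\Mat{n}=\Mat{n^2}$ by
$g\cdot X:=(g\otimes g)X(g\otimes g)^{-1}$. For $X\in W$, let $\|X\|$ be the
largest $p$-adic absolute value of an entry of any of the matrices
\begin{equation}\label{eq:translates}
  (g_1\otimes g_2)\,X\,(g_3\otimes g_4),\qquad g_1,\dots,g_4\in G.
\end{equation}
Then $\|\alpha X\|=|\alpha|_p\|X\|$ and $\|X+Y\|\leq\max\{\|X\|,\|Y\|\}$, and
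$\|X\|=0$ only for $X=0$. All matrices in~\eqref{eq:translates} have the same
norm as $X$. In particular $\|g\cdot X\|=\|X\|$ for $g\in G$.

Consider the averaging operator $E(X):=|C|^{-1}\sum_{c\in C}c\cdot X$.
Substituting $c=\sum_\lambda\lambda(c)e_\lambda$ and using the orthogonality of
characters gives
\[
  E(X)=\sum_{\lambda_1\lambda_2=\lambda_3\lambda_4}
  (e_{\lambda_1}\otimes e_{\lambda_2})\,X\,(e_{\lambda_3}\otimes e_{\lambda_4}),
\]
where the $\lambda_i$ range over the weights of $C$. By
Lemma~\ref{lem:denominator}, this is a linear combination of the
matrices~\eqref{eq:translates} with coefficients of absolute value at most
$\Delta(C)^4$. Therefore
\begin{equation}\label{eq:normE}
  \|E(X)\|\leq\Delta(C)^4\,\|X\|.
\end{equation}

For $B'\in\Omega$ let $T_{B'}:=\sum_f f\otimes f$, where $f$ runs over the
weight projections of $B'$. These projections are a basis of $\alg(B')$.
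Applying all linear functionals to the second tensor factor of $T_{B'}$
therefore produces exactly $\alg(B')$. So it suffices to show that all
$T_{B'}$ are equal. Put
\[
  X_{B'}:=T_{B'}-\frac1{|\Omega|}\sum_{B''\in\Omega}T_{B''}.
\]
We have $g\cdot X_{B'}=X_{gB'g^{-1}}$ for $g\in G$, so all $X_{B'}$ have the
same norm $\rho$. Also, they sum to zero. Choose a representative $B_O$ of each
$C$-orbit $O\subseteq\Omega$. The sum of the $X_{B'}$ over $O$ is
$|O|\,E(X_{B_O})$, and hence
\[
  X_B=-\sum_{O\neq\{B\}}|O|\,E(X_{B_O}).
\]
Each orbit length $|O|$ is a power of $p$, so its $p$-adic absolute value is
$1/|O|$. If $\rho>0$, then by~\eqref{eq:normE} every term on the right has norm
at most $\Delta(C)^4\rho/|O|<\rho$. This gives $\rho=\|X_B\|<\rho$, which is
impossible. Thus $\rho=0$, and all $T_{B'}$ are equal.
\end{proof}

\subsection{Stable Subgroups Commute}

Stability provides the long orbits that Lemma~\ref{lem:average} asks for.

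\begin{proof}[Proof of Theorem~\ref{thm:commute}]
The set of stable $p$-subgroups of $G$ is closed under conjugation, and its
members are abelian. So we only have to show that any two of them commute
elementwise. We use induction on $n=\dim V$. The case $n=1$ is trivial.

Suppose first that $G$ is reducible. Write $V=U_1\oplus U_2$ with nonzero
$G$-invariant subspaces $U_1$ and $U_2$. By Lemma~\ref{lem:restrict} and the
induction hypothesis, any two stable $p$-subgroups commute on $U_1$ and on
$U_2$, and hence on $V$. Thus the theorem holds for all reducible finite
subgroups of $\GL(V)$.

Now let $G$ be arbitrary. For a Sylow $p$-subgroup $P$ of $G$, let $B(P)$ be
the group generated by the stable subgroups of $P$. It is abelian by
Lemma~\ref{lem:diagonal}. By Sylow's theorems the groups $B(P)$ form a single
conjugacy class $\Omega$, and every stable $p$-subgroup of $G$ lies in a member
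of $\Omega$. It is enough to prove that $|\Omega|=1$. We note that
\begin{equation}\label{eq:closed}
  \text{two members of $\Omega$ that commute elementwise are equal.}
\end{equation}
Indeed, they generate a $p$-group and so lie in a common Sylow $p$-subgroup
$P$. Being generated by stable subgroups, both lie in $B(P)$, and both have the
same order as $B(P)$.

Assume that $|\Omega|>1$, and fix $B\in\Omega$. Then $B$ is not normal, so it
does not consist of scalars. Hence $B$ has a stable subgroup $C$ whose subgroup
$Z$ of scalar matrices is proper. Write $\Delta:=\Delta(C)$.
By~\eqref{eq:range} we have $\sigma(C)-\sigma(Z)=5(r(C)-1)$, and so the
stability of $C$ gives
\begin{equation}\label{eq:large}
  |C:Z|>\Delta^5.
\end{equation}

Let $B'\in\Omega\setminus\{B\}$, and let $S$ be the normalizer of $B'$ in $C$.
We bound the order of $S$. The product $SB'$ is a $p$-group, so it permutes a
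frame by (F1). Let $S_0$ be the kernel of $S$ on this frame. We have
$s(S)\leq s(C)=r(C)$ and $s(S_0)\geq1$. Theorem~\ref{thm:frame} therefore
yields
\begin{equation}\label{eq:small}
  |S:S_0|\leq\Delta.
\end{equation}

We claim that $S_0\leq Z$. Let $x\in S_0$. The group $B'$ is generated by
stable subgroups of $SB'$, so it lies in the kernel of $SB'$ on the frame by
Lemma~\ref{lem:diagonal}. Hence $x$ commutes with $B'$. It also commutes with
$B$, since $x\in B$. If $x$ were not scalar, the group generated by $B$ and
$B'$ would preserve a proper eigenspace of $x$ and so be reducible. By the
reducible case its stable $p$-subgroups would commute. Then $B$ and $B'$ would
commute elementwise, contrary to~\eqref{eq:closed}. This proves the claim.

The claim and~\eqref{eq:small} give $|S|\leq\Delta\,|Z|$. By~\eqref{eq:large},
the $C$-orbit of $B'$ has length $|C:S|>\Delta^4$. This holds for every
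$B'\neq B$, so Lemma~\ref{lem:average} applies. It shows that all members of
$\Omega$ lie in the commutative algebra $\alg(B)$. By~\eqref{eq:closed} they
are all equal, which contradicts $|\Omega|>1$.
\end{proof}

\subsection{The Index of the Abelian Normal Subgroup}

For a finite group $G\leq\GL(V)$, let $A(G)$ be the subgroup generated by the
stable $p$-subgroups of $G$ for all primes $p$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorem~\ref{thm:commute}, the group $A:=A(G)$ is a product of abelian
normal subgroups of pairwise coprime orders. So it is abelian and normal. Let
$H\leq G$, let $Q$ be a Sylow $p$-subgroup of $H$, and let $Q^*\leq Q$ be the
stable subgroup from Lemma~\ref{lem:descent}. Then $Q^*\leq H\cap A$. The
exponent of $p$ in $|H:H\cap A|$ is thus an integer that is at most
\[
  \log_p|Q:Q^*|\leq\frac{\sigma(Q)-5}{p-1}\leq\frac{\sigma(H)-5}{p-1}.
\]
By~\eqref{eq:range}, the last numerator is at most $6(r(H)-1)$, and it equals
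$5(r(H)-1)$ if $H$ is abelian.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:jordan}]
Take $H=G$ and use $r(G)\leq n$. Mertens' estimate
$\sum_{p\leq x}(\log p)/p=\log x+\bigO(1)$ shows that, for $m\geq1$,
\[
  \log\mu(m)\leq m\sum_{p\leq m+1}\frac{\log p}{p-1}=m\log m+\bigO(m).\qedhere
\]
\end{proof}

Since stability does not refer to an ambient group, the same bound holds in
Schur's extension of Jordan's theorem to periodic groups.

\begin{corollary}
Let $G\leq\GL_n(\CC)$ be a group all of whose elements have finite order. Then
$G$ has an abelian normal subgroup whose index divides $\mu(6n-6)$.
\end{corollary}

\begin{proof}
Every finitely generated subgroup of $G$ is finite, by a theorem of
Schur~\cite{Schur}. Let $A$ be the normal subgroup generated by all stable
subgroups of $G$. Any two of these lie in $A(H)$ for some finite $H\leq G$, so
$A$ is abelian. Every finitely generated subgroup of $G/A$ is the image of a
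finite group $H\leq G$. Its order divides $\mu(6n-6)$ because $A(H)\leq A$. A
finitely generated subgroup of $G/A$ of largest order is then all of $G/A$.
\end{proof}

The divisibility statement also limits the number of prime factors of the
index. This gives a classification-free bound on the number of generators that
is within a factor $\bigO(\log\log n)$ of the bound $3n/2$, which Kov\'acs and
Robinson~\cite{KR} derived from the classification.

\begin{corollary}
Let $n\geq3$ and let $G\leq\GL_n(\CC)$ be finite. Every chain of subgroups of
$G/A(G)$ has length $\bigO(n\log\log n)$, and $G$ can be generated by
$\bigO(n\log\log n)$ elements.
\end{corollary}

\begin{proof}
Counted with multiplicity, the number of prime factors of $|G:A(G)|$ is at most
$6n\sum_{p\leq6n}1/(p-1)=\bigO(n\log\log n)$. This bounds the length of
subgroup chains in $G/A(G)$, and hence the number of generators needed for that
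group. The group $A(G)$ is isomorphic to a finite subgroup of $(\CC^\times)^n$,
so it is generated by $n$ elements.
\end{proof}

\section{Lower Bounds}\label{sec:lower}

Standard examples show that only the constants in our bounds can be improved.
For $n\geq4$ the symmetric group on $n+1$ points embeds into $\GL_n(\CC)$ and
has no nontrivial abelian normal subgroup. Together with
Corollary~\ref{cor:jordan} this gives $\log J(n)=\Theta(n\log n)$.

The exponent of an individual prime $p\geq5$ also has the right order. The
group $\SL_2(p)$ has an irreducible representation of degree $(p-1)/2$. Its
image has order divisible by $p$, and the abelian normal subgroups of the image
have order at most $2$. The direct product of $m$ copies of the image acts in
dimension $n=m(p-1)/2$. Each of its abelian normal subgroups has index
divisible by $p^m=p^{2n/(p-1)}$.

For the dimension-free statement the remaining gap is smaller.

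\begin{lemma}\label{lem:lower}
For every $m\geq1$ there are a finite group $G\leq\GL_{2m}(\CC)$ and an abelian
subgroup $H$ with $r(H)=m+1$ such that $|H:H\cap A|=5^m$ for every abelian
normal subgroup $A$ of $G$. Hence neither of the factors $5$ and $6$ in
Theorem~\ref{thm:main} can be replaced by a number less than $4$.
\end{lemma}

\begin{proof}
Let $K\leq\GL_2(\CC)$ be generated by the binary icosahedral group and the
scalar matrices of order $5$. Modulo scalars, $K$ is the simple group of order
$60$, so its abelian normal subgroups consist of scalars. An element of order
$5$ in the binary icosahedral group has eigenvalues $\zeta$ and $\zeta^{-1}$,
where $\zeta$ is a primitive fifth root of unity. Multiplying it by $\zeta$
gives $x\in K$ with eigenvalues $\zeta^2$ and $1$.

Let $G:=K^m$ act block diagonally and let $H:=\langle x\rangle^m$. The weights
of $H$ are the trivial one and one further weight for each block. An abelian
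normal subgroup of $G$ is scalar on each block, so it meets $H$ trivially.
Finally, $|H|=5^m=p^{4(r(H)-1)/(p-1)}$ for $p=5$.
\end{proof}

The binary icosahedral group also shows that Lemma~\ref{lem:average} is sharp.
If $B=C$ is one of its six Sylow $5$-subgroups, then the other five form a
single orbit, whose length is exactly $\Delta(C)^4=5$. The six subgroups span
six different algebras.

\section{Conclusion}

We obtained the bound $e^{\bigO(n\log n)}$ in Jordan's theorem without the
classification of finite simple groups. The abelian normal subgroup is
generated by the stable subgroups, and its index is controlled prime by prime
through a linear potential on chains of semisimple algebras.

The best constant in Theorem~\ref{thm:main} lies between $4$ and $6$, and
between $4$ and $5$ for abelian subgroups. We do not know its value. We also do
not obtain the asymptotic formula $\log J(n)=(1+o(1))\,n\log n$, which follows
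from the theorem of Collins. The products of copies of $\SL_2(p)$ in
Section~\ref{sec:lower} show that multiplying worst-case bounds for the
individual primes cannot give a leading constant below $2$. A
classification-free proof of this formula would have to use more, such as
primitivity or an interaction between different primes.

Finally, our averaging argument needs characteristic zero. It would be
interesting to find a substitute that gives a bound of comparable strength in
the theorem of Larsen and Pink.

\end{document}
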